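\documentclass[12pt,reqno,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}
\usepackage{sectsty}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\allsectionsfont{\centering\mdseries\normalsize\scshape}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\Ci{\mathbb{S}^1}
\def\cA{\mathcal{A}}
\def\cR{\mathcal{R}}
\def\cX{\mathcal{X}}
\def\sA{\mathsf{A}}
\def\sB{\mathsf{B}}
\DeclareMathOperator{\osc}{osc}
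\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Kotani theory and quenched linear response\\ for cocycles of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study quenched linear response for cocycles of circle diffeomorphisms $(f_\omega)$ over an arbitrary invertible ergodic base, with no assumption of hyperbolicity or mixing. We prove that for almost every $t$, the cocycle $(f_\omega+t)$ either has finitely many random sinks attracting all but finitely many points, or is absolutely continuously conjugate to a random rotation. The second case can occur on a set of positive measure only if the derivatives of the cocycle are determined by its past. This extends the basic theorems of Kotani theory from projective to nonlinear cocycles. We also show that random sinks have quenched linear response, in the sense of Whitney, at almost every parameter. Consequently, quenched linear response holds at almost every parameter for every smooth cocycle that cannot be predicted from its past. An example shows that the dichotomy fails in degree two.
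\end{abstract}

\section{Introduction}

\subsection{Linear response and hyperbolicity for random dynamical systems}
Let $\sigma$ be an invertible ergodic transformation of a probability space $(\Omega,\mathcal F,\PP)$, and let $T_{\omega,\epsilon}$ be smooth maps depending on $\omega\in\Omega$ and on a real parameter $\epsilon$. They generate the cocycles
\[
T^n_{\omega,\epsilon}=T_{\sigma^{n-1}\omega,\epsilon}\circ\dots\circ T_{\omega,\epsilon}.
\]
A family of probability measures $\mu_{\omega,\epsilon}$ is \emph{equivariant} if $T_{\omega,\epsilon}$ sends $\mu_{\omega,\epsilon}$ to $\mu_{\sigma\omega,\epsilon}$. It is \emph{physical} if it describes the statistics of a set of orbits of positive volume. The \emph{quenched linear response} problem asks whether physical equivariant measures are differentiable in $\epsilon$ for $\PP$-a.e.\ $\omega$, with the derivative predicted by formal perturbation theory.

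For deterministic systems, the answer is positive under uniform hyperbolicity~\cite{Ruelle}. Beyond that setting, the parameter often has to be restricted to a large set, and regularity is then understood in the sense of Whitney. We refer to the survey~\cite{Baladi}, to~\cite{BBS} for unimodal maps, and to~\cite{GS} for circle diffeomorphisms.

For random systems, quenched response was obtained for expanding~\cite{RS}, hyperbolic~\cite{DS}, partially hyperbolic~\cite{CN} and intermittent maps~\cite{DGTS}. Dragi\v cevi\'c, Giulietti and Sedro~\cite{DGS} showed that uniformity in $\omega$ is not needed. Their theorem applies, over a general ergodic base, to circle maps that expand on average. Effective versions were given in~\cite{DH}, and related results in contracting settings appear in~\cite{AB,Fu}.

In these works on random systems, hyperbolicity, or the loss of memory that results from it, is a hypothesis. In~\cite{DGS} it implies $\int\log\min|T'_{\omega,\epsilon}|\,d\PP>0$, which no cocycle of circle diffeomorphisms satisfies. Once such a hypothesis is dropped, the first difficulty is to know whether there is any physical measure to differentiate.

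Two theories produce hyperbolicity without assuming it. The invariance principle \cite{Ledrappier,Baxendale,AV,Malicet} allows nonlinear maps, but its applications rely on independence or on a product structure in the base. Kotani theory \cite{Kotani,Simon,DeiftSimon,AK} allows any ergodic base, but it concerns linear cocycles, and so only projective maps of the circle. It says that for almost every parameter in a suitable family, either the Lyapunov exponent is nonzero or the cocycle is $L^2$-conjugate to rotations. It also says that the second case has measure zero unless the future of the cocycle is a function of its past. We know of no earlier result of this kind for nonlinear cocycles over a general base.

\subsection{Contributions of the present paper}
Let $(f_\omega)$ be any cocycle of $C^1$ circle diffeomorphisms with integrable bi-Lipschitz constants. We prove the following.
\begin{itemize}
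\item For almost every $t$, the cocycle $(f_\omega+t)$ satisfies one of two alternatives. Either it has finitely many hyperbolic sinks and sources that organize all orbits, or it has a unique equivariant measure, whose density is positive and square integrable. In the second case the rotation number obeys a linear response formula (Theorem~\ref{DICH}).
\item The first alternative has positive measure, with an explicit bound, unless the $f_\omega$ are rotations. It has full measure unless all the derivatives $(f_\omega^n)'$, $n\ge1$, are determined by the past (Theorem~\ref{DET}).
\item If these derivatives are not determined by the past and the maps are $C^2$, with log-integrable norms, then quenched linear response holds at almost every parameter (Theorem~\ref{LR1}). The derivative is given by the same series as in~\cite{DGS}.
\end{itemize}
The last statement follows from the first two and from an abstract result (Theorem~\ref{LR}): every \emph{measurable} family of random sinks has quenched linear response at almost every parameter. No uniformity in $\omega$ or in $\epsilon$ is required of the contraction.

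For projective cocycles, the parameter is complexified through the action on the disc. A nonlinear diffeomorphism has no such action. We use instead a random version of Arnold's complex rotation number \cite[\S27]{VIArnold}, which was studied for a single analytic diffeomorphism in \cite{Risler,BG}. We construct it by solving a Cauchy--Riemann equation in a Hilbert space of stationary fields, of the kind used in stochastic homogenization. The central estimate (Proposition~\ref{YOC}) is a length--area argument in the spirit of the Yoccoz inequality and of~\cite{BG}. It shows that a single invariant measure with zero exponent forces the boundary value of the complex rotation number to equal the real one. A harmonic measure estimate then replaces the Thouless formula of the linear theory.

Our response theorems hold along sets of parameters of density one. The Appendix shows that such a restriction cannot be avoided, and that the dichotomy is false for coverings of degree two. We do not prove differentiability of the equivariant densities in the second alternative.

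\subsection{Organization of the paper}
Section~\ref{prel} collects facts on invariant measures and describes the cocycles that have no zero exponent. Section~\ref{ABS} contains the abstract response theorem. In Section~\ref{PC} we state and prove the main results. The Appendix contains two examples.

\section{Preliminaries from ergodic theory}\label{prel}
Throughout, $(\Omega,\mathcal F,\PP)$ is a standard Borel probability space, $\sigma$ is invertible, measure preserving and ergodic, and $\EE$ denotes expectation. We write $\Ci=\R/\Z$ and denote Lebesgue measure by $m$. Circle maps and their lifts are denoted by the same letter.

\begin{definition}\label{COC}
A \emph{cocycle of circle diffeomorphisms} is a measurable family $(T_\omega)_{\omega\in\Omega}$ of orientation preserving $C^1$ diffeomorphisms of $\Ci$ such that
\[
K(\omega):=\max\{\|T_\omega'\|_\infty,\|1/T_\omega'\|_\infty\}
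\]
is integrable. The lifts are chosen so that $T_\omega(0)$ is bounded in $\omega$.
\end{definition}

Let $F(\omega,x)=(\sigma\omega,T_\omega x)$ and write $F^n(\omega,x)=(\sigma^n\omega,T^n_\omega x)$ for $n\in\Z$. An \emph{invariant measure} is an $F$-invariant probability $\mu$ with marginal $\PP$. Its disintegration $(\mu_\omega)$ is an equivariant family. The probabilities with marginal $\PP$ form a weak-$*$ compact subset of the dual of $L^1(\Omega;C(\Ci))$, on which $F$ acts continuously. Hence limit points of Ces\`aro averages are invariant, and ergodic invariant measures exist (see \cite[Chapter 1]{LArnold}). The \emph{exponent} of $\mu$ is $\chi(\mu)=\int\log T_\omega'(x)\,d\mu$. We call $\mu$ \emph{neutral} if it is ergodic and $\chi(\mu)=0$.

The function $T^n_\omega(x)-x$ varies by at most $1$ with $x$. By Birkhoff's theorem, the \emph{rotation number}
\begin{equation}\label{rot}
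\rho=\lim_{n\to\infty}\frac{T^n_\omega(x)-x}{n}=\int(T_\omega(x)-x)\,d\mu
\end{equation}
therefore exists almost surely, and it depends neither on $x$ nor on the invariant measure $\mu$.

The next lemma is the one-dimensional stable manifold theorem.

\begin{lemma}\label{SM}
Let $\mu$ be ergodic with $\chi(\mu)<0$. For $\mu$-a.e.\ $(\omega,x)$, the point $x$ has a neighbourhood $J$ with $|T^n_\omega J|\to0$. Moreover, $\frac1n\log(T^n_\omega)'\to\chi(\mu)$ uniformly on every interval $J\ni x$ such that $|T^n_\omega J|\to0$.
\end{lemma}

\begin{proof}
Let $\osc_\delta(\omega)$ be the largest oscillation of $\log T_\omega'$ on an interval of length $\delta$. By dominated convergence, $\EE\osc_\delta\to0$ as $\delta\to0$. The second claim now follows from Birkhoff's theorem. For the first, choose $\delta$ with $\chi(\mu)+\EE\osc_\delta<0$. Then
\[
q_n:=(T^n_\omega)'(x)\exp\sum_{k<n}\osc_\delta(\sigma^k\omega)\to0
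\]
almost everywhere. If $J\ni x$ and $|J|\le\delta/\sup_nq_n$, induction gives $|T^n_\omega J|\le q_n|J|$.
\end{proof}

\begin{definition}\label{MS}
A cocycle of circle diffeomorphisms is \emph{Morse--Smale} if there are $N\ge1$ and measurable equivariant families of $N$-point sets $\cA_\omega$ and $\cR_\omega$, alternating on the circle, such that for $\PP$-a.e.\ $\omega$:
\begin{itemize}
\item each $x\notin\cR_\omega$ is forward asymptotic to a point of $\cA_\omega$, and $\lim\limits_{n\to\infty}\frac1n\log(T^n_\omega)'(x)<0$;
\item each $x\notin\cA_\omega$ is backward asymptotic to a point of $\cR_\omega$, and $\lim\limits_{n\to\infty}\frac1n\log(T^{-n}_\omega)'(x)<0$.
\end{itemize}
\end{definition}

The hyperbolicity in this definition may be nonuniform, and it need not persist under perturbation. Applying Birkhoff's theorem in both directions of time, we see that
\begin{equation}\label{sinks}
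\cA_\omega=\Big\{x:\lim_{n\to\infty}\tfrac1n\log(T^{-n}_\omega)'(x)>0\Big\},\qquad
\cR_\omega=\Big\{x:\lim_{n\to\infty}\tfrac1n\log(T^{n}_\omega)'(x)>0\Big\}.
\end{equation}

\begin{proposition}\label{MSP}
A cocycle of circle diffeomorphisms is Morse--Smale if and only if it has no neutral measure.
\end{proposition}

\begin{proof}
In a Morse--Smale cocycle, every point of almost every fibre has a nonzero exponent, so there is no neutral measure.

Conversely, assume that there is no neutral measure, and fix an ergodic invariant measure $\mu$. We take $(F,\mu)$ as a new base and cut the circle at the marked point. For $p=(\omega,a)$, this gives the diffeomorphism $\hat T_p(y)=T_\omega(a+y)-T_\omega(a)$ of $[0,1]$. By a \emph{graph} we mean a measurable function $b$ with values in $[0,1]$ such that $\hat T_p(b(p))=b(Fp)$ for $\mu$-a.e.\ $p$.

By ergodicity, the graphs are totally ordered. By Poincar\'e recurrence, two distinct graphs are almost surely not asymptotic in either direction of time. Each graph has a nonzero exponent, since the image of $\mu$ under $p\mapsto(\omega,a+b(p))$ is ergodic.

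A strictly monotone sequence of graphs would converge to a graph $b$. By Lemma~\ref{SM}, applied in forward or backward time, some member of the sequence would be asymptotic to $b$ with positive probability. This is impossible, so there are only finitely many graphs $0=b_0<\dots<b_l=1$.

Suppose that $b_i$ has negative exponent. The points forward asymptotic to $b_i(p)$ form an interval, which is a neighbourhood of $b_i(p)$ in $[0,1]$. Its endpoints are graphs, and it contains no graph other than $b_i$. Thus it extends exactly to the neighbouring graphs, and these must have positive exponents. The symmetric statement holds in backward time. So the signs alternate, and Lemma~\ref{SM} gives the limits required in Definition~\ref{MS}. The resulting subsets of $\Ci$ satisfy~\eqref{sinks}, so they depend only on $\omega$.
\end{proof}

\section{An abstract quenched linear response result for random sinks}\label{ABS}
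In this section the maps may have any degree, and may have critical points. Let $I\subset\R$ be an open interval. A \emph{parameterized $C^2$ cocycle} is a measurable family of $C^2$ maps $(\epsilon,x)\mapsto T_{\omega,\epsilon}(x)$ from $I\times\Ci$ to $\Ci$, whose first and second partial derivatives are bounded by a log-integrable random variable $M(\omega)\ge1$.

\begin{definition}
A \emph{random sink} of $(T_\omega)$ is a measurable family of nonempty finite sets $\cA_\omega$ with the following properties. Almost surely, $T_\omega$ maps $\cA_\omega$ bijectively onto $\cA_{\sigma\omega}$. The uniform measures on the $\cA_\omega$ then define an invariant measure, and $\log|T_\omega'(x)|$ has negative integral for each of its finitely many ergodic components.
\end{definition}

\begin{theorem}\label{LR}
Let $(T_{\omega,\epsilon})$ be a parameterized $C^2$ cocycle and let $S\subset I$ be measurable. Suppose that $(\omega,\epsilon)\mapsto\cA_{\omega,\epsilon}$ is measurable and is a random sink for each $\epsilon\in S$. Let $\mu_{\omega,\epsilon}$ be the uniform measure on $\cA_{\omega,\epsilon}$.

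Then, for a.e.\ $\epsilon\in S$ and $\PP$-a.e.\ $\omega$, there are $C>0$ and a measurable set $E\subset S$ having $\epsilon$ as a density point such that
\begin{equation}\label{resp}
\left|\int\phi\,d\mu_{\omega,\epsilon'}-\int\phi\,d\mu_{\omega,\epsilon}-(\epsilon'-\epsilon)\,\hat\mu_{\omega,\epsilon}(\phi)\right|\le C\|\phi\|_{C^2}|\epsilon'-\epsilon|^2
\end{equation}
for all $\epsilon'\in E$ and $\phi\in C^2(\Ci)$. The derivative is the exponentially convergent series
\begin{equation}\label{formula}
\hat\mu_{\omega,\epsilon}(\phi)=\sum_{n=0}^\infty\int\Big[\big(\phi\circ T^n_{\sigma^{-n}\omega,\epsilon}\big)'\circ T_{\sigma^{-n-1}\omega,\epsilon}\Big]\,\partial_\epsilon T_{\sigma^{-n-1}\omega,\epsilon}\;d\mu_{\sigma^{-n-1}\omega,\epsilon}.
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: the set $E$.} For finite sets $A,A'\subset\Ci$ of equal cardinality, let $d(A,A')$ be the minimum, over bijections $A\to A'$, of the largest displacement. Put $d(A,A')=1$ if the cardinalities differ. Random finite sets form a separable space for convergence in probability. Fix a dense sequence $(B^j)$ in it.

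For $j,k,L_0\in\N$, let $E_\omega(j,k,L_0)$ be the set of $\epsilon\in S$ such that:
\begin{itemize}
\item $T_{\sigma^{-n}\omega,\epsilon}$ maps $\cA_{\sigma^{-n}\omega,\epsilon}$ bijectively onto $\cA_{\sigma^{-n+1}\omega,\epsilon}$ for all $n\ge1$;
\item for every $L\ge L_0$, we have $d(\cA_{\sigma^{-n}\omega,\epsilon},B^j_{\sigma^{-n}\omega})<1/(2k)$ for at least three quarters of the integers $n\in[L,2L)$.
\end{itemize}
Given $\epsilon$ and $k$, there is $j$ with $\PP\big(d(\cA_{\omega,\epsilon},B^j_\omega)<1/(2k)\big)>9/10$. By Birkhoff's theorem, $\epsilon\in\bigcup_{L_0}E_\omega(j,k,L_0)$ for a.e.\ $\omega$. Fubini's theorem and the Lebesgue density theorem now give the following. For a.e.\ $\epsilon\in S$, for a.e.\ $\omega$ and for every $k$, the point $\epsilon$ belongs to some $E_\omega(j,k,L_0)$ and is a density point of it. Fix such an $\epsilon$.

For $\delta_0>0$, put $\gamma(\omega,a)=\delta_0+\sup_{|x-a|\le\delta_0}|T'_{\omega,\epsilon}(x)|$. By monotone convergence, we can choose $\delta_0,\lambda>0$ so that $\log\gamma$ has integral less than $-\lambda$ for each ergodic component of the sink. Then
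\[
\Gamma(\omega)=\max_{a\in\cA_{\omega,\epsilon}}\ \sup_{n\ge0}\ e^{\lambda n}\prod_{i<n}\gamma\big(\sigma^i\omega,T^i_{\omega,\epsilon}a\big)
\]
is almost surely finite. Choose $k$ with $\PP(\Gamma\le k\delta_0/2)>9/10$. Fix a typical $\omega$, and let $E$ be the corresponding set $E_\omega(j,k,L_0)$.

\emph{Step 2: a Lipschitz estimate.} Let $\epsilon'=\epsilon+\delta\in E$. We may assume that $\delta\neq0$ is small. Put $L=\lceil\frac4\lambda\log\frac1{|\delta|}\rceil$. Three subsets of $[L,2L)$ of proportion at least $3/4$ must intersect, so there is $N\in[L,2L)$ such that
\[
d(\cA_{\sigma^{-N}\omega,\epsilon},\cA_{\sigma^{-N}\omega,\epsilon'})<1/k\qquad\text{and}\qquad\Gamma(\sigma^{-N}\omega)\le k\delta_0/2 .
\]
Match the points of these two sets and iterate each pair forward. For a given pair, write $a_n\in\cA_{\sigma^{-n}\omega,\epsilon}$ and $a_n+e_n\in\cA_{\sigma^{-n}\omega,\epsilon'}$ for the lifted orbits, so that $|e_N|<1/k$. We extend $(a_n)$ to the whole backward orbit in the sink.

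Put $\gamma_n=\gamma(\sigma^{-n}\omega,a_n)$, $M_n=M(\sigma^{-n}\omega)$ and $W_n=\sum_{l>n}M_l\,\gamma_{n+1}\cdots\gamma_{l-1}$. By Birkhoff's theorem, $M_n=e^{o(n)}$ and $\gamma_1\cdots\gamma_n=e^{\chi n+o(n)}$ with $\chi<-\lambda$. Hence, with $\kappa=\lambda/20$ and $C$ independent of $\delta$,
\[
\gamma_1\cdots\gamma_n\le Ce^{-\lambda n},\qquad M_n+W_n\le Ce^{\kappa n}.
\]
Whenever $|e_n|\le\delta_0$, we have $|e_{n-1}|\le\gamma_n|e_n|+M_n|\delta|$. Descending induction from $n=N$ gives
\[
|e_n|\le\gamma_{n+1}\cdots\gamma_N|e_N|+|\delta|W_n\le\tfrac12\delta_0e^{-\lambda(N-n)}+C|\delta|e^{\kappa n}.
\]
The induction closes because $|\delta|e^{\kappa N}\le C|\delta|^{3/5}$, which keeps the right side below $\delta_0$. For $n\le n_0:=\lfloor L/2\rfloor$ we have $e^{-\lambda(N-n)}\le\delta^2$, and so $|e_n|\le C|\delta|e^{\kappa n}$.

\emph{Step 3: the derivative.} For $1\le n\le n_0$, Taylor's formula gives
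\[
e_{n-1}=T'_{\sigma^{-n}\omega,\epsilon}(a_n)\,e_n+\delta\,\partial_\epsilon T_{\sigma^{-n}\omega,\epsilon}(a_n)+O(\delta^2e^{3\kappa n}).
\]
We iterate this relation, using $|(T^n_{\sigma^{-n}\omega,\epsilon})'(a_n)|\le Ce^{-\lambda n}$ and $e^{-\lambda n_0}\le C\delta^2$. The result is
\[
e_0=\delta\sum_{n=0}^\infty(T^n_{\sigma^{-n}\omega,\epsilon})'(a_n)\,\partial_\epsilon T_{\sigma^{-n-1}\omega,\epsilon}(a_{n+1})+O(\delta^2).
\]
Expanding $\phi(a_0+e_0)$ and averaging over the pairs proves~\eqref{resp} and~\eqref{formula}.
\end{proof}

\section{Parameterized cocycles of circle diffeomorphisms}\label{PC}
Let $(f_\omega)$ be a cocycle of circle diffeomorphisms, with $K$ as in Definition~\ref{COC}. We denote by $\rho(t)$ the rotation number of $(f_\omega+t)$. This function is nondecreasing, and $\rho(t+1)=\rho(t)+1$. The \emph{past} $\mathcal F^-$ is the $\sigma$-algebra generated by the maps $f_{\sigma^{-n}\omega}$, $n\ge1$, and the null sets.

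\begin{definition}
A cocycle of circle diffeomorphisms is \emph{linearizable} if it has a unique invariant measure, and this measure satisfies
\[
d\mu_\omega=h_\omega\,dm,\qquad h_\omega>0\ \text{a.e.},\qquad\EE\int h_\omega^2\,dm<\infty .
\]
The cocycle $(f_\omega)$ is \emph{predictable} if $\omega\mapsto(f^n_\omega)'$ is $\mathcal F^-$-measurable for every $n\ge1$.
\end{definition}

If $(T_\omega)$ is linearizable, then $H_\omega(x)=\int_0^xh_\omega\,dm$ is a homeomorphism, both $H_\omega$ and $H_\omega^{-1}$ are absolutely continuous, and $H_{\sigma\omega}\circ T_\omega\circ H_\omega^{-1}$ is a rotation.

\begin{example}\label{ARN}
Let $f_\omega(x)=x+\frac{\kappa}{2\pi}\sin2\pi x+\xi(\omega)$, where $0<\kappa<1$ and $\xi\colon\Omega\to[0,1)$ is measurable. The function $(f^2_\omega)'$ determines $\xi(\omega)$. So the cocycle is predictable only if $\xi(\omega)$ is a function of $\xi(\sigma^{-1}\omega),\xi(\sigma^{-2}\omega),\dots$ For instance, no finite-valued forcing of positive entropy gives a predictable cocycle, however poor its mixing properties are.
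\end{example}

The following three theorems are our main results.

\begin{theorem}\label{DICH}
Let $(f_\omega)$ be any cocycle of circle diffeomorphisms. For almost every $t\in\R$, the cocycle $(f_\omega+t)$ is either Morse--Smale or linearizable. For almost every $t$ in the set $\Lambda$ of linearizable parameters, the equivariant densities $h_{\omega,t}$ satisfy
\begin{equation}\label{rhoprime}
\rho'(t)=\EE\int h_{\omega,t}^2\,dm .
\end{equation}
\end{theorem}

\begin{theorem}\label{DET}
In the setting of Theorem~\ref{DICH}:
\begin{enumerate}
\item[(a)] $\displaystyle m(\Lambda\cap[0,1])\le\EE\int\frac{2f_\omega'}{1+f_\omega'}\,dm$, and the right side is less than $1$ unless almost every $f_\omega$ is a rotation;
\item[(b)] if $m(\Lambda)>0$, then $(f_\omega)$ is predictable.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{LR1}
Let $(f_\omega)$ be a cocycle of $C^2$ circle diffeomorphisms that is not predictable, with $\EE\log^+\|f_\omega''\|_\infty<\infty$. Then $T_{\omega,\epsilon}=f_\omega+\epsilon$ is Morse--Smale for a.e.\ $\epsilon$. Its sinks have quenched linear response, in the sense of~\eqref{resp} and~\eqref{formula}, for a.e.\ $\epsilon$ and $\PP$-a.e.\ $\omega$.

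More generally, let $(f_{\omega,\epsilon})$ be any parameterized $C^2$ cocycle that is, for each $\epsilon$, a nonpredictable cocycle of circle diffeomorphisms. Then, for almost every constant $t$, the same conclusions hold for $T_{\omega,\epsilon}=f_{\omega,\epsilon}+t$.
\end{theorem}

\begin{remark}
In both cases of Theorem~\ref{DICH} there are finitely many physical measures, and their basins cover almost every point. For M\"obius maps, Theorems~\ref{DICH} and~\ref{DET}(b) are versions of Kotani's theorems. When $\Omega$ is a point, Theorem~\ref{DICH} says that for every $C^1$ diffeomorphism $f$, almost no $f+t$ is a Denjoy counterexample or is singularly conjugate to an irrational rotation. For smooth $f$ this follows from~\cite{Herman,Tsujii}.
\end{remark}

The proofs are completed in \S\ref{P1}--\S\ref{P3}.

\subsection{Stationary fields and the bilinear relation}
We insert a copy of the cylinder $\Sigma=(0,1)\times\Ci$, with coordinates $(s,x)$, between any two consecutive maps. The translation by $t$ will be spread over this cylinder, where it can be complexified.

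Let $\mathcal Y$ be the space of functions $U(s,x)=Ax+\psi(s,x)$, where $A\in\CC$, $\psi\in H^1(\Sigma)$ and $\int\psi(1,x)\,dx=0$. It is a Hilbert space for the norm $\|\nabla U\|_{L^2(\Sigma)}$. We call $A$ the \emph{period} of $U$. The traces $U(0)$ and $U(1)$ depend continuously on $U$, with values in $\mathcal T=\CC x\oplus H^{1/2}(\Ci)$. Composition with the lift of a $C^1$ circle diffeomorphism is a bounded operator on $\mathcal T$.

Let $\cX$ be the closed subspace of those $U=(U_\omega)\in L^2(\Omega;\mathcal Y)$ for which there are constants $c_\omega(U)$ with
\begin{equation}\label{glue}
U_{\sigma\omega}(0,f_\omega(x))=U_\omega(1,x)+c_\omega(U)\qquad\text{for $\PP$-a.e.\ $\omega$.}
\end{equation}
By ergodicity, the period of $U_\omega$ is a constant $\sA(U)$. We put $\cX_0=\ker\sA$ and $\sB(U)=\EE\,c_\omega(U)$. The integrability of $c_\omega(U)$ is part of Lemma~\ref{BIL} below. On $L^2(\Omega\times\Sigma)$ we use the norm $\|\cdot\|$ and the \emph{bilinear} pairing $\langle g,g'\rangle=\EE\iint_\Sigma gg'$.

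Elements of $\cX$ can be built by interpolation. Let $u_\omega\in\mathcal T$ have a common period $A$, and suppose that the $u_\omega$ are uniformly Lipschitz and uniformly bounded on $[0,1]$. Let $\alpha_\omega$ be a bounded random variable, and set
\begin{equation}\label{interp}
V_{\sigma\omega}(s,y)=(1-s)\big(u_\omega(f_\omega^{-1}y)+\alpha_\omega\big)+s\,u_{\sigma\omega}(y).
\end{equation}
The gradient is square integrable because $\int((f_\omega^{-1})')^2\,dm\le K(\omega)$. We normalize $V_\omega$ by subtracting a constant, which changes $c_\omega(V)$ by a bounded coboundary. Then $V\in\cX$, $\sA(V)=A$ and $\sB(V)=\EE\alpha_\omega$.

\begin{lemma}\label{BIL}
The functional $\sB$ is well defined and continuous on $\cX$. For $U,V\in\cX$,
\begin{equation}\label{bil}
\langle\partial_xU,\partial_sV\rangle-\langle\partial_sU,\partial_xV\rangle=\sA(V)\sB(U)-\sA(U)\sB(V).
\end{equation}
\end{lemma}

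\begin{proof}
For $u=Ax+\psi$ and $v=A'x+\varphi$ in $\mathcal T$, define the continuous bilinear form
\[
[u,v]=\int\varphi\,d\psi+A\int\varphi\,dm-A'\int\psi\,dm .
\]
If $u$ and $v$ are $C^1$, then for every $a\in\R$,
\[
2[u,v]=\int_a^{a+1}(v\,du-u\,dv)+Av(a)-A'u(a).
\]
This shows, by density, that $[u\circ f_\omega,v\circ f_\omega]=[u,v]$ on $\mathcal T$. For constants $c,c'$ we also have $[u+c,v+c']=[u,v]+Ac'-A'c$. Differentiating $[U(s),V(s)]$ in $s$ for smooth functions, and using density again, we get
\begin{equation}\label{stokes}
\iint_\Sigma(\partial_xU\,\partial_sV-\partial_sU\,\partial_xV)=[U(1),V(1)]-[U(0),V(0)],\qquad U,V\in\mathcal Y .
\end{equation}

Now let $U,V\in\cX$. The function $q(\omega)=[U_\omega(1),V_\omega(1)]$ is integrable. By~\eqref{glue}, the left side of~\eqref{stokes} for $U_{\sigma\omega},V_{\sigma\omega}$ equals
\[
q(\sigma\omega)-q(\omega)+\sA(V)c_\omega(U)-\sA(U)c_\omega(V).
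\]
First take for $V$ the field~\eqref{interp} with $u_\omega(x)=x$ and $\alpha_\omega=0$, so that $\sA(V)=1$ and $c_\omega(V)=0$. This shows that $c_\omega(U)$ is integrable and that $\sB$ is continuous. Taking expectations for general $V$ gives~\eqref{bil}.
\end{proof}

For $w\in\CC$, put $D_w=\partial_s+w\partial_x$. We will mostly use~\eqref{bil} in the following form: if $D_wU=0$, then
\begin{equation}\label{key}
\langle\partial_xU,D_wV\rangle=\sA(V)\sB(U)-\sA(U)\sB(V)\qquad\text{for all }V\in\cX .
\end{equation}

\subsection{The complex rotation number}
We write $w=t+i\eta$ and $\HH=\{\eta>0\}$.

\begin{proposition}\label{TAU}
For each $w\in\HH$ there is a unique $U^w\in\cX$ with $\sA(U^w)=1$ and $D_wU^w=0$. It depends holomorphically on $w$. Put
\[
g^w=\partial_xU^w,\qquad\tau(w)=\sB(U^w).
\]
Then $g^w\ne0$ almost everywhere, and
\begin{equation}\label{area}
\Im\tau(w)=\eta\,\|g^w\|^2 .
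\end{equation}
Moreover, every real $V\in\cX$ with $\sA(V)=1$ satisfies
\begin{equation}\label{test}
|\tau(w)-\sB(V)|\le\eta^{-1}\|D_wV\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We claim that $D_w\colon\cX_0\to L^2(\Omega\times\Sigma)$ is an isomorphism. For $U\in\cX_0$, relation~\eqref{bil} with $V=\bar U$ shows that $\langle\partial_sU,\partial_x\bar U\rangle$ is real. Hence
\begin{equation}\label{coer}
\|D_wU\|^2=\|\partial_sU+t\partial_xU\|^2+\eta^2\|\partial_xU\|^2 .
\end{equation}
So $D_w$ is injective on $\cX_0$ and has closed range.

Suppose that $\langle g,D_wU\rangle=0$ for all $U\in\cX_0$. Taking $U$ independent of $x$ gives $\int g\,dx=0$ for a.e.\ $(\omega,s)$. Taking $U$ with compact support in $\Sigma$ gives $D_wg=0$ in the sense of distributions. Let $V$ be the primitive of $g$ in $x$ with zero mean. Then $\partial_sV=-wg$, so $V\in L^2(\Omega;\mathcal Y)$ has period zero and $D_wV=0$. By~\eqref{stokes} and the invariance of $[\cdot,\cdot]$, for all $U\in\cX_0$,
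\[
0=\langle g,D_wU\rangle=\EE\big[V_\omega(1)-V_{\sigma\omega}(0)\circ f_\omega,\;U_\omega(1)\big].
\]
By~\eqref{interp}, we may take $U_\omega(1)=\mathbf 1_G(\omega)e^{2\pi ikx}$ for any $G\in\mathcal F$ and any $k\neq0$. It follows that $V$ satisfies~\eqref{glue}. Thus $V\in\cX_0$, and~\eqref{coer} gives $g=0$. This proves the claim.

Fix any $V^0\in\cX$ of period $1$. Then $U^w=V^0-(D_w|_{\cX_0})^{-1}D_wV^0$ is the unique solution, and it is holomorphic in $w$. The function $g^w_\omega$ is holomorphic in the variable $x-ws$ and has integral $1$, so it is nonzero almost everywhere.

Since $D_w\overline{U^w}=2i\eta\,\overline{g^w}$, relation~\eqref{key} with $V=\overline{U^w}$ gives~\eqref{area}. For real $V$ of period $1$, the number $\sB(V)$ is real, so~\eqref{key} and~\eqref{area} give
\[
|\tau(w)-\sB(V)|^2\le\frac{\Im\tau(w)}{\eta}\|D_wV\|^2\le\frac{|\tau(w)-\sB(V)|}{\eta}\|D_wV\|^2 .\qedhere
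\]
\end{proof}

\begin{remark}\label{shift}
The substitution $U(s,x)\mapsto U(s,x-t(1-s))$ maps the space $\cX$ of $(f_\omega)$ onto that of $(f_\omega+t)$. It preserves $\sA$ and $\sB$, and it turns $D_{w+t}$ into $D_w$. Hence the function $\tau$ of $(f_\omega+t)$ is $\tau(\cdot+t)$. Replacing $f_\omega$ by $f_\omega+1$ leaves $\cX$ unchanged and adds $\sA$ to $\sB$. Therefore $\tau(w+1)=\tau(w)+1$.
\end{remark}

\subsection{Neutral measures}
Define the Borel set
\[
Z=\Big\{t\in\R:\lim_{\eta\downarrow0}\tau(t+i\eta)=\rho(t)\Big\}.
\]

\begin{proposition}\label{YOC}
If $(f_\omega+t)$ has a neutral measure, then $t\in Z$.
\end{proposition}

\begin{proof}
By Remark~\ref{shift} we may assume that $t=0$. Let $\mu$ be neutral. We apply~\eqref{test} to an average of fields that increase by $1$ across a thin tube around a $\mu$-typical orbit.

\emph{Step 1: the width of the tube.} For $p=(\omega,a)$ and $j\in\Z$, put $d_j=(f^j_\omega)'(a)$ and $\Delta_j=\max\{1/d_j,1/d_{j+1}\}$. For $R\ge1$, define
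\[
r(p)=\inf_{k\in\Z}\bigg\{\frac R{d_k}+\sum_{\min(0,k)\le j<\max(0,k)}\Delta_j\bigg\}.
\]
We have $1\le r\le R$, because $d_0=1$ and $\Delta_0,\Delta_{-1}\ge1$. By the chain rule, $r(Fp)/d_1$ is given by the same formula, with the sum taken between $1$ and $k$ instead of between $0$ and $k$. Thus $|r(Fp)/d_1-r(p)|\le\Delta_0$, that is,
\begin{equation}\label{width}
|r(Fp)-f_\omega'(a)\,r(p)|\le\max\{1,f_\omega'(a)\}.
\end{equation}

Atkinson's theorem~\cite{Atkinson} says that, over an ergodic system, the Birkhoff sums of an integrable function of mean zero almost surely return infinitely often to every neighbourhood of $0$. Applied to $F$ and to $F^{-1}$, it gives $\sum_{j\ge0}\Delta_j=\sum_{j<0}\Delta_j=\infty$. Consequently,
\begin{equation}\label{wide}
r(p)\to\infty\quad\text{as }R\to\infty,\qquad\text{for $\mu$-a.e.\ }p.
\end{equation}

\emph{Step 2: the test field.} Let $0<\eta<1/R$. Let $v_p\in\mathcal T$ be the function of period $1$ given by
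\[
v_p(x)=a+\min\Big\{1,\frac{x-a}{\eta\,r(p)}\Big\},\qquad a\le x\le a+1 .
\]
It does not depend on the lift of $a$. Let $V$ be the field~\eqref{interp} with
\[
u_\omega=\int v_{(\omega,a)}\,d\mu_\omega(a),\qquad\alpha_\omega=\int(f_\omega(a)-a)\,d\mu_\omega(a).
\]
Then $V$ is real, $\sA(V)=1$, and $\sB(V)=\rho(0)$ by~\eqref{rot}. Since $\mu$ is invariant, $V_{\sigma\omega}$ is, up to a constant, the $\mu_\omega$-average of the functions
\[
V^p=(1-s)v^0+sv^1,\qquad\text{where}\quad v^0=v_p\circ f_\omega^{-1}+f_\omega(a)-a,\quad v^1=v_{Fp}.
\]
By~\eqref{test} and Jensen's inequality,
\begin{equation}\label{energy}
|\tau(i\eta)-\rho(0)|\le\int\bigg(\iint_\Sigma\eta\,|\partial_xV^p|^2+\frac1\eta|\partial_sV^p|^2\bigg)d\mu(p).
\end{equation}

\emph{Step 3: its energy.} Write $r_0=f_\omega'(a)r(p)$, $r_1=r(Fp)$ and $\underline r=\min\{r(p),r(Fp)\}$. By convexity,
\[
\eta\iint_\Sigma|\partial_xV^p|^2\le\max\Big\{\frac{K(\omega)}{r(p)},\frac1{r(Fp)}\Big\}\le\frac{K(\omega)}{\underline r}.
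\]
Next, $\partial_sV^p=v^1-v^0$ is bounded by $1$ and is supported in an arc of length at most $\eta K(\omega)R$ starting at $f_\omega(a)$. So the second term in~\eqref{energy} is at most $K(\omega)R$. Substituting $x=f_\omega(a)+\eta z$, we see that as $\eta\to0$ this term tends to
\[
\int_0^\infty\Big(\min\Big\{1,\frac z{r_1}\Big\}-\min\Big\{1,\frac z{r_0}\Big\}\Big)^2dz=\frac{(r_1-r_0)^2}{3\max\{r_0,r_1\}}\le\frac{K(\omega)}{\underline r}.
\]
The last inequality follows from~\eqref{width}, by treating $f'_\omega(a)\ge1$ and $f'_\omega(a)<1$ separately. Dominated convergence now gives
\[
\limsup_{\eta\to0}|\tau(i\eta)-\rho(0)|\le2\int\frac{K(\omega)}{\underline r}\,d\mu .
\]
By~\eqref{wide} and dominated convergence, the right side tends to $0$ as $R\to\infty$.
\end{proof}

\subsection{Boundary values}
The next lemma combines L\"owner's lemma on harmonic measure with the monotonicity of $\rho$.

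\begin{lemma}\label{LOW}
For almost every $t\in Z$, we have $\limsup_{\eta\downarrow0}\|g^{t+i\eta}\|<\infty$.
\end{lemma}

\begin{proof}
Almost every $t\in Z$ is a density point of $Z$ at which $\rho$ is differentiable. Fix such a point and put $C=\rho'(t)+1$. For small $\eta$, the function $\rho$ maps $[t-\eta,t+\eta]$ into $J=(\rho(t)-C\eta,\rho(t)+C\eta)$.

Let $P(z)$ be the harmonic measure of $J$ in $\HH$, seen from $z$. By~\eqref{area}, $\tau$ maps $\HH$ into $\HH$, so $P\circ\tau$ is a bounded nonnegative harmonic function. Its vertical limit equals $1$ at each point of $Z\cap[t-\eta,t+\eta]$. Seen from $t+i\eta$, the interval $[t-\eta,t+\eta]$ has harmonic measure $1/2$. Since $t$ is a density point, for small $\eta$ we get
\[
\frac14\le P(\tau(t+i\eta))\le\frac{2C\eta}{\pi\Im\tau(t+i\eta)}.
\]
By~\eqref{area}, $\|g^{t+i\eta}\|^2\le8C/\pi$.
\end{proof}

For real $t$, the solutions $U\in\cX$ of $D_tU=0$ have a simple meaning. They are the fields with $\partial_xU_\omega(s,x)=h_\omega(x+t(1-s))$, where $h\in L^2(\Omega\times\Ci)$ satisfies
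\begin{equation}\label{equiv}
h_{\sigma\omega}(f_\omega(x)+t)\,f_\omega'(x)=h_\omega(x).
\end{equation}
Indeed, \eqref{equiv} is the derivative of~\eqref{glue}. It says that $h_\omega\,dm$ is equivariant for $(f_\omega+t)$. We also have $\sA(U)=\int h_\omega\,dm$.

\begin{lemma}\label{REAL}
There is a set $Z_1\subset Z$ of full measure in $Z$ such that, for $t\in Z_1$:
\begin{enumerate}
\item[(i)] the $L^2$ solutions of~\eqref{equiv} are the multiples of a single family of probability densities $h_{\omega,t}$, and the corresponding field $U^t$ satisfies $\sB(U^t)=\rho(t)$;
\item[(ii)] $g^w$ converges weakly to $g^t:=\partial_xU^t$ whenever $w\to t$ with $\|g^w\|$ bounded;
\item[(iii)] $\|g^w\|\le\dfrac{|w-t|}{\Im w}\,\|g^t\|$ for all $w\in\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U,V\in\cX_0$ satisfy $D_tU=D_{t'}V=0$, with $t\ne t'$ real. Then~\eqref{key} gives $(t-t')\langle\partial_xU,\partial_x\bar V\rangle=0$. So the spaces $\partial_x(\cX_0\cap\ker D_t)$, $t\in\R$, are mutually orthogonal. Since $L^2(\Omega\times\Sigma)$ is separable, $\cX_0\cap\ker D_t=\{0\}$ for all but countably many $t$. We obtain $Z_1$ by removing from $Z$ these countably many points and the null set of Lemma~\ref{LOW}.

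Let $t\in Z_1$ and let $w\to t$ with $\|g^w\|$ bounded, which is possible by Lemma~\ref{LOW}. Then $U^w$ is bounded in $\cX$. Every weak limit point has period $1$ and lies in $\ker D_t$, and there is at most one such field. We call it $U^t$. This proves (ii), and $\sB(U^t)=\lim\tau(t+i\eta)=\rho(t)$.

If $h$ is the corresponding solution of~\eqref{equiv}, then $|h|$ is also a solution, and hence a multiple of $h$. So $h\ge0$, which proves (i).

Finally, \eqref{key} gives $\tau(w)-\rho(t)=(w-t)\langle g^w,g^t\rangle$. Taking imaginary parts and using~\eqref{area} proves (iii).
\end{proof}

The map $t\mapsto g^t$ is measurable, being a pointwise weak limit of continuous maps into a separable space. By Lusin's theorem, $Z_1$ is covered, up to a null set, by countably many compact sets $Q\subset Z_1$ of positive measure and diameter less than $1$ on which $t\mapsto g^t$ is norm continuous. The following is a vector-valued form of Privalov's uniqueness theorem.

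\begin{lemma}\label{PRIV}
Let $Q$ be one of these sets.
\begin{enumerate}
\item[(i)] For a.e.\ $t\in Q$, we have $g^t\neq0$ almost everywhere on $\Omega\times\Sigma$.
\item[(ii)] If a closed subspace of $L^2(\Omega\times\Sigma)$ contains $g^t$ for a.e.\ $t\in Q$, then it contains $g^w$ for all $w\in\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\mathcal D=\{w:\dist(\Re w,Q)<\Im w<1\}$ is a Jordan domain with rectifiable boundary, and $\partial\mathcal D\cap\R=Q$. By Lemma~\ref{REAL}(iii), $\|g^w\|$ is bounded on $\mathcal D$. Let $\varphi$ be a conformal map from the unit disc onto $\mathcal D$. It extends to a homeomorphism of the closures. By the theorem of F.\ and M.\ Riesz \cite[\S6.3]{Pommerenke}, sets of zero length on the two boundaries correspond to each other.

Write $g^{\varphi(z)}=\sum_{n\ge0}G_nz^n$, so that $\sum\|G_n\|^2<\infty$. Let $G(\zeta)=\sum G_n\zeta^n$, $|\zeta|=1$, be the boundary function. Along a sequence $r\uparrow1$ we have $g^{\varphi(r\zeta)}\to G(\zeta)$ in norm for a.e.\ $\zeta$. By Lemma~\ref{REAL}(ii), $G(\zeta)=g^{\varphi(\zeta)}$ for a.e.\ $\zeta\in\varphi^{-1}(Q)$.

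Recall that a nonzero function in the Hardy space $H^2$ has nonzero boundary values almost everywhere. For a.e.\ $p\in\Omega\times\Sigma$, the function $\sum G_n(p)z^n$ lies in $H^2$. It is nonzero, because $G_0(p)=g^{\varphi(0)}(p)\ne0$ by Proposition~\ref{TAU}. Fubini's theorem now gives (i).

For (ii), let $g$ annihilate the subspace. The bounded holomorphic function $\langle g^{\varphi(z)},g\rangle$ has boundary value zero a.e.\ on $\varphi^{-1}(Q)$. So $\langle g^w,g\rangle$ vanishes on $\mathcal D$, and hence on $\HH$.
\end{proof}

\subsection{Proof of Theorem \ref{DICH}}\label{P1}
If $t\notin Z$, then $(f_\omega+t)$ is Morse--Smale by Propositions~\ref{YOC} and~\ref{MSP}.

For a.e.\ $t\in Z$, Lemmas~\ref{REAL} and~\ref{PRIV} give a positive, square integrable equivariant density $h=(h_{\omega,t})$. The corresponding invariant measure is ergodic. Indeed, if $G$ is an invariant set, then $\mathbf 1_Gh$ solves~\eqref{equiv}, so it is a multiple of $h$.

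Uniqueness follows by Furstenberg's argument~\cite{Furstenberg}. The homeomorphisms $H_\omega(x)=\int_0^xh_{\omega,t}\,dm$ conjugate the cocycle to a cocycle of rotations for which $\PP\times m$ is ergodic. Let $\nu$ be any invariant measure of the latter. Its fibrewise convolution with a continuous probability density is invariant and absolutely continuous, so it equals $\PP\times m$. Letting the density tend to a Dirac mass gives $\nu=\PP\times m$.

Thus a.e.\ $t\in Z$ is linearizable. The two alternatives exclude each other, so $\Lambda$ and $Z$ agree up to a null set. Finally, for $t,t'\in Q$, relation~\eqref{key} gives
\[
\rho(t)-\rho(t')=(t-t')\langle g^t,g^{t'}\rangle .
\]
(A general formula for increments of $\rho$ in terms of invariant measures appears in~\cite{DGK}.) Let $t$ be a density point of $Q$ at which $\rho$ is differentiable. Letting $t'\to t$ in $Q$, we obtain $\rho'(t)=\|g^t\|^2$, which is~\eqref{rhoprime}.\qed

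\subsection{Proof of Theorem \ref{DET}}\label{P2}
(a) By~\eqref{equiv}, $\int h_{\sigma\omega,t}^2\,dm=\int h_{\omega,t}^2/f_\omega'\,dm$. For a.e.\ $t\in\Lambda$, the Cauchy--Schwarz inequality and~\eqref{rhoprime} give
\[
1\le\EE\int h_{\omega,t}^2\,\frac{1+f_\omega'}{f_\omega'}\,dm\ \cdot\ \EE\int\frac{f_\omega'}{1+f_\omega'}\,dm=\rho'(t)\ \EE\int\frac{2f_\omega'}{1+f_\omega'}\,dm .
\]
We integrate over $\Lambda\cap[0,1]$ and use $\int_0^1\rho'\,dt\le1$. The last assertion follows from $\int f_\omega'\,dm=1$ and the strict concavity of $u\mapsto2u/(1+u)$.

\medskip
(b) Assume that $m(\Lambda)>0$.

\emph{Step 1: the past determines $U^w$.} Let $t\in Z_1\cap\Lambda$, and write $T_\omega=f_\omega+t$. The measures $\frac1n\sum_{k=1}^n(T^k_{\sigma^{-k}\omega})_*m$ are $\mathcal F^-$-measurable in $\omega$. Their weak-$*$ limit points are invariant, so by uniqueness they converge to $h_{\omega,t}\,dm$. Since $L^2(\Omega,\mathcal F^-)$ is weakly closed, $h_{\omega,t}$ and $g^t_\omega$ are $\mathcal F^-$-measurable. By Lemma~\ref{PRIV}(ii), so are $g^w_\omega$ and $U^w_\omega$ for every $w\in\HH$.

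\emph{Step 2: the limit $w\to i\infty$.} By Remark~\ref{shift}, $\tau(w)-w$ is a holomorphic function of $e^{2\pi iw}$ on the punctured disc. Its imaginary part is $\eta(\|g^w\|^2-1)\ge0$, so the singularity at the origin is removable. In particular, $\Im\tau(i\eta)-\eta$ is bounded for $\eta\ge1$.

For $j=0,1$, let $u^j_k$ be the Fourier coefficients of $U^{i\eta}_\omega(j,x)-x$. The equation $D_{i\eta}U^{i\eta}=0$ gives $u^0_k=e^{-2\pi k\eta}u^1_k$ for $k\neq0$. Computing~\eqref{area} by Parseval's identity, we find
\[
\Im\tau(i\eta)-\eta=\pi\,\EE\sum_{k\ge1}k\,(1-e^{-4\pi k\eta})\big(|u^1_k|^2+|u^0_{-k}|^2\big).
\]
So, as $\eta\to\infty$, both traces remain bounded in $L^2(\Omega;\mathcal T/\CC)$. Moreover, the negative modes of $U^{i\eta}_\omega(1)$ and the positive modes of $U^{i\eta}_\omega(0)$ tend to zero. Along a subsequence, $U^{i\eta}_\omega(1)$ and $U^{i\eta}_{\sigma\omega}(0)$ converge weakly to limits $\Phi_\omega$ and $\Psi_\omega$. Condition~\eqref{glue} is linear and closed, so it passes to weak limits. Thus, modulo constants,
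\begin{equation}\label{weld}
\Phi_\omega=\Psi_\omega\circ f_\omega,
\end{equation}
where $\Phi_\omega-x$ has only positive modes and $\Psi_\omega-x$ has only negative modes.

\emph{Step 3: $\Phi_\omega$ determines $f_\omega$ up to an additive constant.} Problem~\eqref{weld} has at most one solution modulo constants. Indeed, the difference $\psi$ of two solutions $\Phi$ has only nonnegative modes, while $\psi\circ f_\omega^{-1}$ has only nonpositive modes. The quantity $[\psi,\bar\psi]=2\pi i\sum k|\hat\psi_k|^2$ is invariant under composition with $f_\omega^{-1}$, so $\psi$ is constant.

A $C^1$ diffeomorphism is quasisymmetric. The conformal welding theorem \cite[\S II.7]{LV} therefore provides conformal maps $\Phi$ and $\Psi$, from the upper and lower halves of $\CC/\Z$ onto the upper and lower sides of a Jordan curve in $\CC/\Z$, such that $\Phi=\Psi\circ f_\omega$ on $\Ci$. These maps are injective, so they have finite Dirichlet integral near $\Ci$. Their boundary values thus lie in $\mathcal T$ and solve~\eqref{weld}.

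Hence $\Phi_\omega$ parameterizes the Jordan curve, up to translation. The curve determines $\Psi$ up to an automorphism of the lower half of $\CC/\Z$, that is, up to a rotation. This determines $f_\omega=\Psi^{-1}\circ\Phi$ up to an additive constant.

\emph{Step 4: induction.} Let $\omega$ and $\tilde\omega$ have the same past and be conditionally independent given it. A random variable is $\mathcal F^-$-measurable if and only if it almost surely takes the same value at $\omega$ and $\tilde\omega$. We claim that for each $n\ge0$ there is a real random variable $\beta_n$ such that, almost surely,
\[
f^n_{\tilde\omega}=f^n_\omega+\beta_n\qquad\text{and}\qquad U^w_{\sigma^n\tilde\omega}(1,\cdot+\beta_n)=U^w_{\sigma^n\omega}(1,\cdot)\ \text{ modulo constants},
\]
the second identity holding for each $w\in\HH$. For $n=0$ this is Step 1, with $\beta_0=0$.

Assume the claim for $n$. Passing to the weak limit gives $\Phi_{\sigma^n\tilde\omega}(\cdot+\beta_n)=\Phi_{\sigma^n\omega}$ modulo constants. The left side solves~\eqref{weld} for the diffeomorphism $f_{\sigma^n\tilde\omega}(\cdot+\beta_n)$. By Step 3,
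\[
f_{\sigma^n\tilde\omega}(\cdot+\beta_n)=f_{\sigma^n\omega}+\beta_{n+1}
\]
for some $\beta_{n+1}$, which gives the first identity for $n+1$. By~\eqref{glue}, the second identity for $n+1$ holds for the traces at $s=0$. A solution of $D_wU=0$ is determined by its trace at $s=0$, so the identity holds at $s=1$ as well.

The claim shows that $(f^n_{\tilde\omega})'=(f^n_\omega)'$ for all $n$, so $(f_\omega)$ is predictable.\qed

\subsection{Proof of Theorem \ref{LR1}}\label{P3}
By Theorems~\ref{DICH} and~\ref{DET}(b), the cocycle $(f_\omega+\epsilon)$ is Morse--Smale for $\epsilon$ in a set $S$ of full measure. The sets $\cA_{\omega,\epsilon}$ are random sinks, and they are jointly measurable because they are given by the Borel condition~\eqref{sinks}. Theorem~\ref{LR} gives the first assertion.

For the second, note that by Proposition~\ref{MSP} a cocycle is Morse--Smale exactly when, for a.e.\ $\omega$, the limit of $\frac1n\log(T^n_\omega)'(x)$ exists and is nonzero for every $x$. By the measurable projection theorem, the set of pairs $(\epsilon,t)$ for which $(f_{\omega,\epsilon}+t)$ is Morse--Smale is therefore Lebesgue measurable. For each $\epsilon$, it contains almost every $t$. By Fubini's theorem, for almost every $t$ it contains almost every $\epsilon$, and Theorem~\ref{LR} applies again.\qed

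\appendix
\section{Two examples showing the limits of the results}
In both examples $f_\omega=f+\xi(\omega)$, where the variables $\xi(\sigma^n\omega)$ are independent and uniform on $[0,1)$, and $T_{\omega,t}=f_\omega+t$. For every $x$ and $t$, the points $T^n_{\omega,t}(x)$, $n\ge1$, are then independent and uniform on $\Ci$.

\begin{example}[Exceptional parameters cannot be avoided]
Let $f$ be a smooth diffeomorphism other than a rotation. The cocycle is not predictable, and the law of the circle maps $T_{\omega,t}$ does not depend on $t$. So every parameter is Morse--Smale, with the same $N$. Moreover, $\rho(t)=\rho(0)+t$. We claim that, almost surely, there is no interval on which $t\mapsto\cA_{\omega,t}$ agrees almost everywhere with a continuous family of $N$-point sets.

Otherwise this happens with positive probability on some fixed interval $[t_1,t_2]$, and then almost surely by ergodicity. Let $W(\omega)<\infty$ be the largest displacement between $t_1$ and $t_2$ of a continuous lift of one of the $N$ branches. If $a(t)$ is such a lift over $\omega$, then $T^n_{\omega,t}(a(t))$ is one over $\sigma^n\omega$. Hence $W(\sigma^n\omega)\ge n(t_2-t_1)+o(n)$, which contradicts Poincar\'e recurrence.

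Thus the sinks of Theorem~\ref{LR1} need not be continuous on any interval, even after a change on a null set. For projective cocycles, exceptional parameters are studied in detail in~\cite{GK}.
\end{example}

\begin{example}[The dichotomy fails in degree two]
Choose a smooth covering $f$ of degree two with $f'>0$ and $\int\log f'\,dm=0$. One is found by interpolating between the doubling map and a covering whose derivative is very small on most of the circle. For every $t$ and $x$, the sequence $S_n=\log(T^n_{\omega,t})'(x)$ is, after its first step, a centred nondegenerate random walk.

The proof of Lemma~\ref{SM} applies to coverings. So a random sink would give $\lim S_n/n<0$ on a set of positive $\PP\times m$ measure, which is impossible.

Now suppose that $d\mu=h\,d\PP\,dm$ is an invariant probability. Equivariance gives
\[
\log h\circ F^n\ge\log h-S_n\qquad\mu\text{-a.e.}
\]
The central limit theorem for $S_n$ remains valid under every absolutely continuous probability~\cite{Renyi}. Hence the laws of $\log h\circ F^n$ under $\mu$ are not tight, which contradicts invariance. Thus, for every $t$, this cocycle has neither a random sink nor an absolutely continuous equivariant measure.
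\end{example}

\end{document}
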